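# Finite-Time Blow-up or Spectral Concentration for Anisotropic Solutions to the Gravity Water Wave Kinetic Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the long-time behavior of the four-wave kinetic equation for deep-water gravity waves, with the exact collision kernel and with no symmetry or size restriction on the data. We prove that every nonzero solution breaks down in finite time, unless the peaks of its spectrum become arbitrarily large compared with its averages over dyadic annuli. With no further hypothesis, it follows that no nonzero solution remains bounded for all time in a weighted $L^\infty$ space above the scaling exponent $19/4$. The proof rests on a new Lyapunov functional, obtained by averaging the logarithm of a regularized entropy over all amplitude levels. Each scale can decrease this functional only at a bounded rate, while the scattering of short waves by long waves increases it at every higher scale.

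## 1. Introduction

Hasselmann's kinetic equation [10] describes how resonant quartets redistribute wave action among deep-water gravity waves, and it is the nonlinear core of ocean wave forecasting. Wave turbulence theory predicts that energy moves to short waves along the Kolmogorov–Zakharov spectrum $|k|^{-4}$. Since this spectrum holds only a finite energy at large $|k|$, the transfer is expected to reach infinite wave number in finite time; see [13].

Rigorous work on wave kinetic equations includes their derivation from the Schrödinger equation [3] and their local theory [1, 9, 19]. For gravity waves, Pan and Wu [14] proved a quadratic bound on the collision kernel and constructed local solutions. Deng, Ionescu and Pusateri [4] then established local well-posedness in weighted Sobolev spaces. These two results leave open what happens at later times, and even whether a solution can remain bounded forever.

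In this paper we show that no nonzero solution remains bounded. We also reduce finite-time blow-up, for arbitrary anisotropic data, to the absence of concentration within dyadic annuli.

### 1.1. Mathematical Setup and Main Result

We work in the physical dimension, $k\in\mathbb R^2$, with $\omega(k)=|k|^{1/2}$. The equation is
$$\partial_tf=\mathcal Q[f],\qquad \mathcal Q[f](k_0)=\iiint T\,\delta(\Sigma)\delta(\Omega)\,P[f]\,dk_1dk_2dk_3. \tag{WKE}$$
Here $f_i=f(k_i)$, $\omega_i=\omega(k_i)$, and
$$P[f]=f_2f_3(f_0+f_1)-f_0f_1(f_2+f_3),$$
$$\Sigma=k_0+k_1-k_2-k_3,\qquad \Omega=\omega_0+\omega_1-\omega_2-\omega_3 .$$
The kernel $T$ is recalled in Section 2. It is homogeneous of degree $6$, so (WKE) is invariant under $f\mapsto\lambda^{19/4}f(t,\lambda k)$.

Let $L^p_s$ have the norm $\|\langle k\rangle^sf\|_{L^p}$. By [14, Theorem 1.2], every datum in
$$\mathcal B=\{f\in L^2_{32}\cap L^\infty_{20}:f\ge0\}$$
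has a local solution that is bounded in $\mathcal B$ and continuous in $L^1$. Our results apply to a larger class.

**Definition 1.1.** A *solution* on $[0,t_*)$ is a nonnegative $f\in C([0,t_*);L^1)$ that is bounded in $L^\infty_{19/4}$ on compact subintervals and satisfies $f(t)=f(0)+\int_0^t\mathcal Q[f(s)]\,ds$.

Solutions conserve the wave action $N=\int f$ and the energy $E=\int\omega f$ (Lemma 2.3).

Let $D_j=\{2^j\le|k|<2^{j+1}\}$. Write $s_j$ for the essential supremum of $f$ on $D_j$, and $\bar f_j$ for its mean there. The corresponding scale-invariant amplitudes are $a_j=2^{19j/4}s_j$ and $b_j=2^{19j/4}\bar f_j$. The *contrast* of $f$ is
$$\mathcal C[f]=\sup_{j\in\mathbb Z}\ \frac{a_j}{\sup_{i\in\mathbb Z}2^{-|i-j|/2}\,b_i}.$$
For $0<\alpha\le1/10$ we also set
$$\mathcal S_\alpha[f]=\sum_j2^{19j/2}s_j^{2+\alpha},\qquad \mathcal A_\alpha[f]=\sum_j2^{19j/2}\bar f_j^{\,2+\alpha}.$$

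**Theorem 1.2.** *Let $f$ be a solution on $[0,t_*)$ with $f(0)\neq0$.*

*(i) If $\mathcal C[f(t)]\le K$ for all $t<t_*$, then $t_*$ is at most a finite constant depending only on $K$, $N$, $E$ and $\|f(0)\|_\infty$.*

*(ii) If $t_*=\infty$, then*
$$\lim_{\alpha\to0}\ \limsup_{t\to\infty}\ \frac{\int_0^t\mathcal A_\alpha[f(s)]\,ds}{\int_0^t\mathcal S_\alpha[f(s)]\,ds}=0 .$$

*(iii) If $t_*=\infty$, then for every $\epsilon\in(0,1)$,*
$$\lim_{t\to\infty}\frac1t\int_0^t\big\|(|k|^{19/4-\epsilon}+|k|^{19/4+\epsilon})f(s)\big\|_\infty^3\,ds=\infty .$$

**Corollary 1.3.** *Every nonzero maximal solution in $\mathcal B$ is unbounded in $\mathcal B$. Its lifespan is finite unless its contrast is unbounded.*

**Remark 1.** For a nonzero solution in $\mathcal B$, the contrast is bounded on every compact time interval. A uniform bound on it allows anisotropy of any fixed strength. It also allows arbitrary growth of the amplitude and arbitrary motion of the spectrum toward large $|k|$. It only forbids peaks that become ever higher relative to the surrounding averages.

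**Remark 2.** We do not prove that every solution blows up in finite time, because we have not excluded the concentration in (ii). Statement (iii) and the first assertion of Corollary 1.3 are unconditional. The constant in (i) comes from a compactness argument and is not explicit.

These results follow from one inequality. For $\mu>0$ and $f\ne0$ define
$$F_\mu[f]=\int\log\Big(1+\frac f\mu\Big)dk,\qquad \mathcal L_\alpha[f]=\int_0^\infty\mu^{\alpha-1}\log\frac{\mu F_\mu[f]}{N}\,d\mu .$$
Since $z/(1+z)\le\log(1+z)\le z$, we have $\mu/(\mu+\|f\|_\infty)\le\mu F_\mu/N\le1$. Hence
$$-C_\alpha\|f\|_\infty^\alpha\le\mathcal L_\alpha[f]\le0. \tag{1.1}$$

**Theorem 1.4.** *There is an absolute constant $C_0$ with the following property. For every $L\ge1$ there is $\alpha_L\in(0,1/10]$ such that, for $0<\alpha\le\alpha_L$, every nonzero solution satisfies*
$$\mathcal L_\alpha[f(t)]-\mathcal L_\alpha[f(0)]\ge\int_0^t\big(L\,\mathcal A_\alpha[f(s)]-C_0\,\mathcal S_\alpha[f(s)]\big)\,ds .$$

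The proofs are completed in Section 4.

### 1.2. Comparison with Isotropic Kinetic Models and Our Approach

The closest earlier results concern isotropic solutions of other models. Escobedo and Velázquez [6] proved condensation and energy transfer for the kinetic Schrödinger equation. Soffer and Tran [16] treated an acoustic three-wave equation, and Staffilani and Tran [17] treated four-wave and mixed equations. These works use moments that become monotone after averaging over angles. Such an average is not available for anisotropic spectra. The entropy $\int\log f$ is formally monotone without symmetry, but it equals $-\infty$ for every integrable spectrum.

We use instead the diffusion of short waves on a long-wave background. This mechanism was described by Korotkevich, Nazarenko, Pan and Shatah [11], and the correct size of the long–short interaction is given in [8, 14]. It is the part of the collision operator that Pan and Wu isolate as dissipative. They use its sign to obtain upper bounds, whereas we use its coercivity to force growth. The use of a small exponent to make a sum over many scales dominate the interactions within one scale is reminiscent of Elgindi's work [5] on the Euler equations.

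Two auxiliary lemmas also have classical models. Lemma 2.4 is related to Lions' compactness theorem for the Boltzmann gain term [12], and it uses the Strichartz representation of resonant integrals, as in [7]. Lemma 2.5 is in the spirit of the spreading of positivity in [15].

### 1.3. Outline of the Proof

**Entropy at a fixed level.** The functional $F_\mu$ behaves like the entropy where $f\gg\mu$, and like a multiple of the conserved wave action where $f\ll\mu$. Its production can therefore be significantly negative only on quartets whose amplitudes reach across the level $\mu$.

**The negative part.** After division by $F_\mu$ and integration over the levels, the negative part is at most $C\mathcal S_\alpha$. The constant does not depend on $\alpha$ (Proposition 3.2).

**The positive part.** An annulus carrying wave action scatters all much shorter waves. A Hardy inequality for this scattering (Lemma 3.3) shows that the annulus contributes at all lower levels, with a sum over levels that diverges. Compactness makes this divergence uniform over rough spectra (Proposition 3.4).

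**The choice of $\alpha$.** For small $\alpha$, the weight $\mu^\alpha$ is nearly constant over as many levels as we wish. The positive part then exceeds any prescribed multiple of $\mathcal A_\alpha$, up to an error $C\mathcal S_\alpha$.

## 2. Structure of the Collision Kernel

Put $[x,y]_\pm=x\cdot y\pm|x||y|$, and define
$$X(a,b;c,d)=[a,c]_-[b,d]_--2(\omega_a-\omega_c)^2\big(\omega_b\omega_d[a,c]_++\omega_a\omega_c[b,d]_+\big)+\frac{4(\omega_a-\omega_c)^2[a,c]_+[b,d]_+}{|a-c|-(\omega_a-\omega_c)^2},$$
$$\begin{aligned}B(a,b;c,d)={}&-12|a||b||c||d|+[a,b]_+[c,d]_+-2(\omega_a+\omega_b)^2\big(\omega_c\omega_d[a,b]_-+\omega_a\omega_b[c,d]_-\big)\\&+\frac{4(\omega_a+\omega_b)^2[a,b]_-[c,d]_-}{|a+b|-(\omega_a+\omega_b)^2}+X(a,b;c,d)+X(a,b;d,c).\end{aligned}$$
As in [14, Section 2], the kernel is $T=V^2$, where
$$V=-\frac{B(k_0,k_1;k_2,k_3)+B(k_1,k_0;k_2,k_3)+B(k_2,k_3;k_0,k_1)+B(k_3,k_2;k_0,k_1)}{64\pi^2(\omega_0\omega_1\omega_2\omega_3)^{1/2}} .$$
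Since $|a-c|-(\omega_a-\omega_c)^2\ge2\min(\omega_a,\omega_c)|\omega_a-\omega_c|$, the fraction in $X$ extends by zero to $a=c$. Thus $V$ is continuous on $(\mathbb R^2\setminus\{0\})^4$.

We quote two estimates from [14, Proposition 2.1 and Lemma A.1]. On the resonant manifold $\Sigma=0$, $\Omega=0$,
$$T\le C\Big(\min_{j<l}(|k_j|^2+|k_l|^2)\Big)^2\sum_j|k_j|^2, \tag{2.1}$$
and for all $x,y\neq0$,
$$|\nabla\omega(x)-\nabla\omega(y)|\ge\frac{|x-y|}{2\omega_x\omega_y(\omega_x+\omega_y)}. \tag{2.2}$$

Let $d\Gamma=T\delta(\Sigma)\delta(\Omega)\,dk_0dk_1dk_2dk_3$. This measure is invariant under $k_0\leftrightarrow k_1$, under $k_2\leftrightarrow k_3$, and under
$$\iota:(k_0,k_1,k_2,k_3)\mapsto(k_3,k_2,k_1,k_0).$$
Let $\mathcal R$ be the set of resonant quartets with $|k_1|\le|k_0|$ and $|k_2|\le|k_3|$. It is preserved by $\iota$, and its images under the first two exchanges cover the resonant manifold. On $\mathcal R$,
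$$\frac14\le\frac{|k_1|}{|k_2|}\le4,\qquad\frac14\le\frac{|k_0|}{|k_3|}\le4,\qquad T\le C|k_0|^2|k_2|^4. \tag{2.3}$$
To see this, use $\iota$ to assume $\omega_1\ge\omega_2$. Then $\omega_0\le\omega_3\le2\omega_0$ and $\omega_0+\omega_3\ge3\omega_1-\omega_2$. Hence
$$(\omega_1-\omega_2)(3\omega_1-\omega_2)\le|k_3|-|k_0|\le\omega_1^2+\omega_2^2,$$
which gives $\omega_1\le2\omega_2$. The bound on $T$ follows from (2.1).

### 2.1. The long–short limit

**Proposition 2.1.** *We have $V(k,k,k,k)=|k|^3/(2\pi^2)$. Moreover, there is a real-analytic function $\tau$ on the two-torus, nonzero almost everywhere, such that on $\mathcal R$, as $|k_1|/|k_0|\to0$,*
$$V=|k_0||k_1|^2\Big(\tau(\theta_1,\theta_2)+O\big(\sqrt{|k_1|/|k_0|}\big)\Big).$$
*Here $\theta_i$ is the angle from $k_0$ to $k_i$.*

*Proof.* First take $k_1=k_2=e_1$ and $k_0=k_3=w^2e_1$ with $w\ge1$. All brackets $[\cdot,\cdot]_-$ vanish, and each of the four terms $B$ equals
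$$-12w^4+4w^4-8w^3(w-1)^2+8w^4(w-1)=-8w^3 .$$
Thus $V=w^2/(2\pi^2)$. The case $w=1$ gives the first assertion.

In general, by rotation and scaling, take $|k_1|=1$ and $k_0=\epsilon^{-2}e_1$. Put $q=k_1-k_2=k_3-k_0$. The equation $\Omega=0$ reads
$$\omega_2=1+\epsilon^{-1}\big(1-|e_1+\epsilon^2q|^{1/2}\big).$$
For small $\epsilon$ it has a unique solution $|k_2|\in[1/4,4]$. By the implicit function theorem, this solution is analytic in $(\epsilon,\theta_1,\theta_2)$ near $\epsilon=0$, and it equals $1$ at $\epsilon=0$.

For $l\in\{1,2\}$ and $s\in\{0,3\}$, the function $\epsilon\big(|k_s\pm k_l|-(\omega_s\pm\omega_l)^2\big)$ is analytic and equals $\mp2$ at $\epsilon=0$. The only other denominator in $B$ is $|q|-(\omega_1-\omega_2)^2$. Since $|\omega_1-\omega_2|=|\omega_0-\omega_3|\le\epsilon|q|$, the fractions with this denominator contribute $O(\epsilon^{-1})$ to $V$. Therefore
$$V=\epsilon^{-4}U(\epsilon,\theta_1,\theta_2)+O(\epsilon^{-1}),$$
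with $U$ analytic near $\epsilon=0$. By (2.3), $V=O(\epsilon^{-2})$. This forces $U=\epsilon^2\tau(\theta_1,\theta_2)+O(\epsilon^3)$ with $\tau$ analytic. The first computation gives $\tau(0,0)=1/(2\pi^2)$, so the zero set of $\tau$ is null. ∎

### 2.2. The resonant measure

**Lemma 2.2.** *For $z\ne0$, $c\in\mathbb R$ and $r>0$,*
$$\int_{|x|\le r}\delta\big(\omega(x+z)-\omega(x)-c\big)\,dx\le Cr^{3/2}\,\frac{r+|z|}{|z|}. \tag{2.4}$$
*Consequently, for every $G\ge0$,*
$$\int_{\mathcal R}G(k_0,k_2)\,d\Gamma\le C\iint_{|p|\le4|k|}\frac{|k|^3|p|^{11/2}}{|k-p|}\,G(k,p)\,dp\,dk. \tag{2.5}$$

*Proof.* By (2.2), the argument of the delta function has gradient at least $|z|/(4r^{1/2}(r+|z|))$. Its zero set is a semialgebraic curve of bounded complexity, so almost every line meets it in a bounded number of points. By Crofton's formula, its length in $\{|x|\le r\}$ is at most $Cr$. The coarea formula gives (2.4).

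For (2.5), fix $k_0=k$ and $k_2=p$. Apply (2.3), and then (2.4) with $x=k_1$, $z=k-p$ and $r=4|p|$. ∎

**Lemma 2.3.** *If $0\le f\le M\langle k\rangle^{-19/4}$, then $\|\langle k\rangle^{1/2}\mathcal Q[f]\|_1\le CM^3$. For $|\varphi|\le C\langle k\rangle^{1/2}$,*
$$\int\varphi\,\mathcal Q[f]\,dk=\frac14\int P[f]\,(\varphi_0+\varphi_1-\varphi_2-\varphi_3)\,d\Gamma. \tag{2.6}$$
*In particular, solutions are locally Lipschitz in $L^1$ and conserve $N$ and $E$.*

*Proof.* On $\mathcal R$, each monomial of $P[f]$ is at most $CM^3\langle k_0\rangle^{-19/4}\langle k_2\rangle^{-19/2}$. By (2.5), its integral against $\langle k_0\rangle^{1/2}d\Gamma$ is at most
$$CM^3\int\langle k\rangle^{-9/4}\int_{|p|\le4|k|}\frac{|k|}{|k-p|}\langle p\rangle^{-4}\,dp\,dk\le CM^3 .$$
All integrals therefore converge absolutely, and (2.6) follows by symmetrization. ∎

The next two lemmas are proved in Appendix A.

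**Lemma 2.4 (weak continuity).** *Let $K\subset\mathbb R^2\setminus\{0\}$ be a compact annulus, let $W$ be a bounded Borel function on $K^4$, and let $a,b,c\in\{0,1,2,3\}$ be distinct. If $u^n,v^n,w^n$ converge weakly-$*$ in $L^\infty(K)$ to $u,v,w$, then*
$$\int_{K^4}W\,u^n(k_a)v^n(k_b)w^n(k_c)\,d\Gamma\longrightarrow\int_{K^4}W\,u(k_a)v(k_b)w(k_c)\,d\Gamma .$$

**Lemma 2.5 (no closed sets).** *If $S\subset\mathbb R^2$ and its complement both have positive measure, then*
$$\Gamma\{k_0\notin S,\ k_1,k_2,k_3\in S\}>0 .$$

## 3. Dissipativity and Entropy Bounds

For $f\ge0$ and $\mu>0$, set
$$y_i=f_i+\mu,\qquad h=\log(1+f/\mu),\qquad m(x)=\min(x/\mu,1),$$
$$H_\mu=P[f]\Big(\frac1{y_0}+\frac1{y_1}-\frac1{y_2}-\frac1{y_3}\Big).$$
The function $H_\mu$ is invariant under the three symmetries of $\Gamma$. We write $H_\mu^\pm\ge0$ for its positive and negative parts. By (2.6), a solution satisfies
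$$\frac d{dt}F_\mu[f]=\frac14\int H_\mu\,d\Gamma. \tag{3.1}$$

**Lemma 3.1.** *For every quartet,*
$$H_\mu\ge f_1f_2(h_0-h_3)^2-2|f_0-f_3||f_1-f_2|. \tag{3.2}$$
*If $f_0=\max_if_i$, then*
$$H_\mu^-\le2\mu f_0\,m(f_0)m(f_2)m(f_3). \tag{3.3}$$

*Proof.* We have
$$H_\mu=\big(f_1f_2(f_3-f_0)+f_0f_3(f_2-f_1)\big)\Big(\frac{f_3-f_0}{y_0y_3}+\frac{f_2-f_1}{y_1y_2}\Big).$$
Expanding the product and using $(y_3-y_0)^2/(y_0y_3)\ge\log^2(y_3/y_0)$ gives (3.2).

For (3.3) we may assume $f_2\ge f_3$. Put
$$\xi=\frac{f_3-f_1}{y_1y_3},\qquad\zeta=\frac{f_0-f_2}{y_0y_2}\ge0,\qquad p=\frac{f_0f_2}{y_0y_2},\qquad p'=\frac{f_1f_3}{y_1y_3}\le p .$$
Then
$$H_\mu=y_0y_1y_2y_3\,(p\xi-p'\zeta)(\xi-\zeta).$$
This can be negative only if $0<\xi<\zeta$, and in that case
$$H_\mu^-\le y_0y_1y_2y_3\,(p-p')\,\xi\zeta\le(p-p')(f_3-f_1)f_0 .$$
If $f_3\le\mu$, we conclude from $p\le m(f_0)m(f_2)$ and $f_3=\mu\,m(f_3)$.

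Suppose $f_3>\mu$. The inequality $\xi<\zeta\le1/y_3$ gives $f_3-f_1<y_1$. Also $p-p'\le1-p'\le2\mu/y_1$. Hence $H_\mu^-\le2\mu f_0$, which is (3.3) in this case. ∎

### 3.1. The negative part

**Proposition 3.2.** *There is an absolute constant $C$ such that, for $0<\alpha\le1/10$ and nonzero $0\le f\in L^\infty_{19/4}$,*
$$\int_0^\infty\frac{\mu^{\alpha-1}}{F_\mu[f]}\int H_\mu^-\,d\Gamma\,d\mu\le C\,\mathcal S_\alpha[f].$$

*Proof.* Let $x=\max_if_i$. Each of the pairs $\{0,1\}$ and $\{2,3\}$ contains one index from $\{0,3\}$ and one from $\{1,2\}$. So (3.3) and the symmetries of $H_\mu$ give
$$H_\mu^-\le2\mu\,x\,m(x)\,m\big(\max(f_0,f_3)\big)\big(m(f_1)+m(f_2)\big).$$
It suffices to integrate over $\mathcal R$, and by $\iota$ it suffices to treat the term containing $m(f_2)$.

Let $\sigma_j=\max_{|l-j|\le2}s_l$, and consider the quartets in $\mathcal R$ with $k_2\in D_i$ and $k_0\in D_j$. By (2.3) we have $i\le j+2$, $\max(f_0,f_3)\le\sigma_j$, and $x\le\sigma_{ij}:=\max(\sigma_i,\sigma_j)$. By (2.5), the integral of $m(f_2)$ over these quartets is at most
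$$C\,2^{4j+11i/2}\int m(f)\,dk\le C\,2^{4j+11i/2}F_\mu[f].$$
Therefore
$$\frac1{F_\mu}\int H_\mu^-\,d\Gamma\le C\sum_{i\le j+2}2^{4j+11i/2}\,\mu\,\sigma_{ij}\,m(\sigma_{ij})\,m(\sigma_j).$$
Since $m(\sigma_j)\le(\sigma_j/\mu)^{9/10}$, we have
$$\int_0^\infty\mu^\alpha m(\sigma_{ij})m(\sigma_j)\,d\mu\le C\sigma_j^{9/10}\sigma_{ij}^{1/10+\alpha},$$
uniformly for $0<\alpha\le1/10$.

Put $n_j=2^{19j/2}\sigma_j^{2+\alpha}$ and $\vartheta=9/(10(2+\alpha))$. The integral in the statement is then at most
$$C\sum_{i\le j+2}\Big(2^{-11(j-i)/2}\,n_j+2^{-(19\vartheta/2-4)(j-i)}\,n_i^{1-\vartheta}n_j^{\vartheta}\Big).$$
Here $\vartheta\ge3/7$, so $19\vartheta/2-4\ge1/14$. By Young's inequality the sum is at most $C\sum_jn_j\le C\mathcal S_\alpha$. ∎

### 3.2. Scattering of short waves

Let $g\ge0$ be bounded and supported in $D_0$. For $|k|>50$, define the rate of jumps from $k$ to $k+q$ by
$$J_g(k,q)=\int T(k,k_1,k_1-q,k+q)\,g(k_1)\,g(k_1-q)\,\delta(\Omega)\,dk_1 .$$
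By (2.3) and (2.4),
$$0\le J_g(k,q)\le C\|g\|_\infty^2\,|k|^2|q|^{-1}\mathbf 1_{|q|\le4}. \tag{3.4}$$
The associated Dirichlet form is
$$\mathcal E_g(h)=\int_{|k_0|>50}g_1g_2(h_0-h_3)^2\,d\Gamma=\int_{|k|>50}\int J_g(k,q)\big(h(k+q)-h(k)\big)^2dq\,dk .$$

**Lemma 3.3.** *If $g\ne0$, there are $R\ge100$ and $\ell>0$, depending on $g$, such that*
$$\int J_g(k,q)\,dq\ge\ell|k|^2\quad\text{for }|k|>R,\qquad \mathcal E_g(h)\ge\ell\int_{|k|>R}h^2\quad\text{for }h\in L^2(\mathbb R^2).$$

*Proof.* **Step 1: The limiting rates.** For a unit vector $e$, put
$$\rho_e(q)=\int|k_1|^4\,\tau(\theta_1,\theta_2)^2\,g(k_1)g(k_1-q)\,\delta\big(\omega(k_1)-\omega(k_1-q)\big)\,dk_1,$$
where $\theta_1,\theta_2$ are the angles from $e$ to $k_1$ and $k_1-q$. The map $e\mapsto\rho_e$ is continuous into $L^1$. In polar coordinates with axis $e$,
$$\int\rho_e\,dq=2\int_1^2r^{13/2}\iint\tau(\theta_1,\theta_2)^2g(r,\theta_1)g(r,\theta_2)\,d\theta_1d\theta_2\,dr .$$
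This is positive by Proposition 2.1. Hence $\int\rho_e\ge3c$ for some $c>0$ and all $e$.

We claim that
$$\big\||k|^{-2}J_g(k,\cdot)-\rho_{k/|k|}\big\|_{L^1}\to0\quad\text{as }|k|\to\infty. \tag{3.5}$$
It suffices to consider sequences with $k/|k|\to e$. Suppose first that $g$ is continuous, and fix $q\ne0$. The integral $J_g(k,q)$ is taken over the level curve
$$\omega(k_1)-\omega(k_1-q)=\omega(k+q)-\omega(k).$$
The right side tends to $0$, and by (2.2) the left side has no critical points. Proposition 2.1 thus gives pointwise convergence in $q$. Dominated convergence, with (3.4), gives (3.5).

For general $g$, take a continuous $\tilde g$ supported in $D_0$ with $0\le\tilde g\le\|g\|_\infty$. For $k_1,k_2\in D_0$ and $k_3=k+k_1-k_2$, both $|\nabla_{k_1}\Omega|$ and $|\nabla_{k_2}\Omega|$ are at least $1/4$. As in Lemma 2.2, the integral of $\delta(\Omega)$ over $D_0$ in either variable is therefore bounded. This gives
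$$|k|^{-2}\|J_g(k,\cdot)-J_{\tilde g}(k,\cdot)\|_{L^1}\le C\|g\|_\infty\|g-\tilde g\|_1,$$
and the same estimate holds for $\rho_e$. The claim follows by approximation, and it implies the first assertion of the lemma.

**Step 2: Comparison of nearby points.** The family $\{\rho_e\}$ is compact in $L^1$. So there is $r\in(0,1)$ such that $\|\rho_e-\rho_e(\cdot-z)\|_1\le c$ for all $e$ and all $|z|\le r$. By (3.5), if $R$ is large, $|k|>R$ and $|z|\le r$, then
$$\int\min\big(J_g(k,x-k),\,J_g(k+z,x-k-z)\big)\,dx\ge c|k|^2 .$$
Multiply the inequality
$$(h(k+z)-h(k))^2\le2(h(x)-h(k))^2+2(h(x)-h(k+z))^2$$
by this minimum, and integrate in $x$ and $k$. We obtain
$$\int_{|k|>R}|k|^2\big(h(k+z)-h(k)\big)^2dk\le\frac4c\,\mathcal E_g(h). \tag{3.6}$$

**Step 3: A discrete Hardy inequality.** Fix $z=\pm re_1$ and let $U=\{|k|>R,\ k\cdot z>0\}$, so that $U+z\subset U$. Let $w(k)=k\cdot z/r^2$ and $w_n=\min(w,n)$. Since $w_n\ge0$ on $U$,
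$$\int_Uw_n(k+z)h(k+z)^2\,dk\le\int_Uw_nh^2\,dk .$$
Hence
$$\begin{aligned}\int_U\big(w_n(k+z)-w_n(k)\big)h(k)^2\,dk&\le\int_Uw_n(k+z)\big(h(k)^2-h(k+z)^2\big)\,dk\\&\le2\|h\|_{L^2(U)}\,\big\|(w+1)\big(h(\cdot+z)-h\big)\big\|_{L^2(U)} .\end{aligned}$$
The left side tends to $\|h\|_{L^2(U)}^2$ as $n\to\infty$, and $w+1\le2|k|/r$ on $U$. Using (3.6) and adding the two choices of sign completes the proof. ∎

### 3.3. The positive part

We distribute the quartets among the scales by the weights
$$\chi_j=\tfrac13\min\big(2^{-j}\kappa,\ 2^j/\kappa\big),\qquad\kappa=\min_i|k_i|,$$
which satisfy $\sum_j\chi_j\le1$. Set
$$\mathcal P_\mu[f]=\int\chi_0H_\mu^+\,d\Gamma,\qquad\Psi(k)=|k|^{-17/4}+|k|^{-5}.$$

**Proposition 3.4.** *For all $A,M\ge1$ there is $\mu_0\in(0,1)$ such that every $f$ with $0\le f\le M\Psi$ and with mean $1$ on $D_0$ satisfies*
$$\int_{\mu_0}^1\frac{\mathcal P_\mu[f]}{F_\mu[f]}\,\frac{d\mu}\mu\ge A .$$

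*Proof.* Suppose that $f^n$ violates the conclusion with $\mu_0=1/n$. After passing to a subsequence, $f^n$ generates a Young measure [2]. That is, there are probability measures $\nu_k$ on $[0,M\Psi(k)]$ such that $\phi(f^n)\to\int\phi\,d\nu_k$ weakly-$*$ on every compact annulus, for every continuous $\phi$.

Put $h_\mu^n=\log(1+f^n/\mu)$. Denote the weak limits of $f^n$, $h^n_\mu$ and $(h^n_\mu)^2$ by $u$, $v_\mu$ and $w_\mu$. Since $\log(1+M\Psi/\mu)\in L^1\cap L^2$, we have
$$F_\mu[f^n]\to\bar F_\mu:=\int v_\mu\,dk>0 .$$
Let $\bar{\mathcal P}_\mu=\liminf_n\mathcal P_\mu[f^n]$. By Fatou's lemma,
$$\int_0^1\frac{\bar{\mathcal P}_\mu}{\bar F_\mu}\,\frac{d\mu}\mu\le A. \tag{3.7}$$
We will show that this integral diverges. Below, constants may depend on $M$ and on the Young measure, but not on $\mu$ or $n$.

The set $S=\{u>0\}$ meets $D_0$ in a set of positive measure. Off $S$ we have $v_\mu=w_\mu=0$. On $S$, Fatou's lemma gives
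$$\liminf_{\mu\to0}\frac{v_\mu(k)}{|\log\mu|}>0,\qquad\liminf_{\mu\to0}\frac{w_\mu(k)}{|\log\mu|^2}>0. \tag{3.8}$$
Also, for every $R$ and all $\mu\le1/2$,
$$\int_{|k|\le R}v_\mu\,dk\le C_R|\log\mu|. \tag{3.9}$$

**Case 1: $S$ is essentially bounded.** By Lemma 2.5 there are a compact annulus $K$ and a set $Z\subset K^4$ with $\Gamma(Z)>0$, on which $k_0\notin S$ and $k_1,k_2,k_3\in S$. On $Z$ the weight $\chi_0$ is bounded below and the $f^n$ are bounded. By (3.2) and the inequality $(h_0-h_3)^2\ge\frac12h_3^2-h_0^2$,
$$\mathcal P_\mu[f^n]\ge c\int_Zf^n_1f^n_2\Big(\tfrac12h^n_\mu(k_3)^2-h^n_\mu(k_0)^2\Big)d\Gamma-C .$$
Lemma 2.4 applies to both terms, and the second tends to zero because $k_0\notin S$. Thus
$$\bar{\mathcal P}_\mu\ge\frac c2\int_Zu(k_1)u(k_2)w_\mu(k_3)\,d\Gamma-C .$$
By (3.8) and Fatou's lemma, $\bar{\mathcal P}_\mu\ge c'|\log\mu|^2$ for small $\mu$. By (3.9), $\bar F_\mu\le C|\log\mu|$. This contradicts (3.7).

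**Case 2: $S$ is not essentially bounded.** Let $g^n=f^n\mathbf 1_{D_0}$ and $g=u\mathbf 1_{D_0}$, and take $R,\ell$ from Lemma 3.3 for $g$. Consider the quartets with $k_1,k_2\in D_0$ and $|k_0|>50$. On them $\chi_0\ge1/6$. By (3.4), the integral over them of the last term in (3.2) is at most $C\int_{|k|>50}|k|^2\Psi\,dk<\infty$. Hence
$$\bar{\mathcal P}_\mu\ge\tfrac16\,\mathcal D_\mu-C,\qquad\mathcal D_\mu:=\liminf_n\mathcal E_{g^n}(h^n_\mu). \tag{3.10}$$

We first bound $\mathcal D_\mu$ below in terms of $v_\mu$. Put $\psi=v_\mu(k_0)-v_\mu(k_3)$. For every $R'$,
$$\mathcal E_{g^n}(h_\mu^n)\ge\int_{50<|k_0|<R'}g^n_1g^n_2\Big(2\psi\big(h^n_\mu(k_0)-h^n_\mu(k_3)\big)-\psi^2\Big)d\Gamma .$$
Each term has at most three factors depending on $n$, so Lemma 2.4 applies. Letting $n\to\infty$ and then $R'\to\infty$, we get
$$\mathcal D_\mu\ge\mathcal E_g(v_\mu)\ge\ell\int_{|k|>R}v_\mu^2. \tag{3.11}$$

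We next account for the oscillations of $h_\mu^n$. Let $O=\{R+4<|k|<R'\}$. Use $(h_0-h_3)^2\ge|k_0|^{-2}(h_0^2-2h_0h_3)$, which holds for $|k_0|\ge1$, and then (3.4). This gives
$$\mathcal E_{g^n}(h^n_\mu)\ge\int_{k_0\in O}\frac{g^n_1g^n_2\,h^n_\mu(k_0)^2}{|k_0|^2}\,d\Gamma-C\int_O\int_{|q|\le4}\frac{h^n_\mu(k)\,h^n_\mu(k+q)}{|q|}\,dq\,dk .$$
By Lemmas 2.4 and 3.3, the first term has a limit that is at least $\ell\int_Ow_\mu$. In the second term, the convolution with $|q|^{-1}\mathbf 1_{|q|\le4}$ converges pointwise and boundedly. So that term converges to the same expression with $v_\mu$ in place of $h^n_\mu$, which is at most $C\int_{|k|>R}v_\mu^2$. Letting $R'\to\infty$ and using (3.11), we obtain
$$Y_\mu:=\int_{|k|>R+4}w_\mu\,dk\le C\,\mathcal D_\mu. \tag{3.12}$$

Set $X_\mu=\int_{|k|>R+4}v_\mu\,dk$. The set $S\cap\{|k|>R+4\}$ has positive measure. By (3.8), therefore, $Y_\mu\to\infty$ as $\mu\to0$, and $X_\mu\ge c|\log\mu|$ for small $\mu$. Together with (3.9), (3.10) and (3.12), this gives $\mu_1\in(0,1)$ such that
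$$\frac{\bar{\mathcal P}_\mu}{\bar F_\mu}\ge c\,\frac{Y_\mu}{X_\mu}\qquad\text{for }0<\mu\le\mu_1 .$$

Finally, $h=\log(1+x/\mu)$ satisfies $\partial_\mu(\mu h)=h-1+e^{-h}\le h^2/2$. Hence $\partial_\mu(\mu X_\mu)\le Y_\mu/2$, and
$$\int_{\mu'}^{\mu_1}\frac{Y_\mu}{X_\mu}\,\frac{d\mu}\mu\ge2\log\frac{\mu_1X_{\mu_1}}{\mu'X_{\mu'}} .$$
By dominated convergence, $\mu'X_{\mu'}\to0$ as $\mu'\to0$. The right side therefore tends to infinity, which again contradicts (3.7). ∎

## 4. Proof of the Main Theorem

*Proof of Theorem 1.4.* At each time, put
$$I^\pm=\int_0^\infty\frac{\mu^{\alpha-1}}{F_\mu[f]}\int H_\mu^\pm\,d\Gamma\,d\mu .$$
By Proposition 3.2, $I^-\le C\mathcal S_\alpha$, and $\mathcal S_\alpha$ is locally bounded in time by Definition 1.1. Divide (3.1) by $F_\mu$, and integrate in time and against $\mu^{\alpha-1}d\mu$. Since $N$ is conserved, Tonelli's theorem gives
$$\mathcal L_\alpha[f(t)]-\mathcal L_\alpha[f(0)]=\frac14\int_0^t(I^+-I^-)\,ds. \tag{4.1}$$
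It remains to bound $I^+$ from below at a fixed time.

Write $\beta_j=2^{19j/2}\bar f_j^{\,2+\alpha}$. Call $j$ *good* if
$$\beta_j\ge\frac1L\sum_i2^{-|i-j|/4}\,2^{19i/2}s_i^{2+\alpha}.$$
The other indices contribute at most $C\mathcal S_\alpha/L$ to $\mathcal A_\alpha=\sum_j\beta_j$.

For good $j$ we have $\bar f_j>0$. The function $\tilde f(k)=f(2^jk)/\bar f_j$ has mean $1$ on $D_0$, and it satisfies
$$\tilde f^{\,2+\alpha}\le L\,2^{|i|/4-19i/2}\quad\text{on }D_i .$$
Since $\alpha\le1/10$, this implies $\tilde f\le32L\Psi$.

Let $\mu_0$ be given by Proposition 3.4 with $A=8L$ and $M=32L$. Choose $\alpha_L\le1/10$ so that $\mu_0^{\alpha_L}\ge1/2$. Under $k\mapsto2^jk$ the measure $\Gamma$ scales by $2^{23j/2}$. Hence, with $\tilde\mu=\mu/\bar f_j$,
$$\frac1{F_\mu[f]}\int\chi_jH_\mu^+\,d\Gamma=2^{19j/2}\bar f_j^{\,2}\,\frac{\mathcal P_{\tilde\mu}[\tilde f]}{F_{\tilde\mu}[\tilde f]} .$$
The integral of this expression against $\mu^{\alpha-1}d\mu$ is at least $8L\mu_0^\alpha\beta_j\ge4L\beta_j$. Summing over good $j$ and using $\sum_j\chi_j\le1$, we find
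$$I^+\ge4L\,\mathcal A_\alpha-C\mathcal S_\alpha,$$
with an absolute constant $C$. The theorem follows from (4.1). ∎

*Proof of Theorem 1.2.* Choose $j_0$ with $2^{j_0/2}N\le E/2$. At every time,
$$\frac E2\le\int_{|k|\ge2^{j_0}}\omega f\,dk\le C\sum_{j\ge j_0}2^{5j/2}\bar f_j\le C\,\mathcal A_\alpha^{1/(2+\alpha)}\sum_{j\ge j_0}2^{\left(\frac52-\frac{19}{4+2\alpha}\right)j}.$$
The last sum is bounded uniformly for $\alpha\le1/10$. Thus
$$\mathcal S_\alpha\ge\mathcal A_\alpha\ge c_1, \tag{4.2}$$
where $c_1>0$ depends only on $N$ and $E$. By (1.1) and Theorem 1.4, for $\alpha\le\alpha_L$ and $t<t_*$,
$$L\int_0^t\mathcal A_\alpha\,ds\le C_0\int_0^t\mathcal S_\alpha\,ds+C_\alpha\|f(0)\|_\infty^\alpha. \tag{4.3}$$

(i) We may assume $K\ge1$. The contrast bound and the inequality $19\alpha/4<1/2$ give
$$\mathcal S_\alpha=\sum_j2^{-19\alpha j/4}a_j^{2+\alpha}\le K^3\sum_{i,j}2^{-19\alpha j/4-|i-j|}\,b_i^{2+\alpha}\le C_1K^3\mathcal A_\alpha,$$
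with $C_1$ absolute. Take $L=C_0C_1K^3+1$ and $\alpha=\alpha_L$. Then (4.2) and (4.3) yield
$$c_1t_*\le C_\alpha\|f(0)\|_\infty^\alpha .$$

(ii) By (4.2), $\int_0^t\mathcal S_\alpha\,ds\to\infty$. Dividing (4.3) by this integral shows that the upper limit in (ii) is at most $C_0/L$ for every $\alpha\le\alpha_L$. Since $L$ is arbitrary, (ii) follows.

(iii) Let $Z(s)$ be the norm that appears in (iii). Then $s_j\le CZ\,2^{-19j/4-\epsilon|j|}$. For $19\alpha/4\le\epsilon$ this gives $\mathcal S_\alpha\le C_\epsilon(1+Z^3)$, with $C_\epsilon$ independent of $\alpha$. By (4.2) and (4.3),
$$\liminf_{t\to\infty}\frac1t\int_0^t(1+Z^3)\,ds\ge\frac{Lc_1}{C_0C_\epsilon}$$
for every $L$. ∎

*Proof of Corollary 1.3.* Suppose that a nonzero maximal solution is bounded in $\mathcal B$ on $[0,t_*)$. If $t_*=\infty$, this contradicts Theorem 1.2(iii).

If $t_*<\infty$, then $f(t)$ has a limit in $L^1$ as $t\to t_*$, by Lemma 2.3. This limit belongs to $\mathcal B$ by Fatou's lemma. The existence theorem of [14] then extends the solution, which contradicts maximality.

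The second assertion is Theorem 1.2(i). ∎

## Appendix A. Auxiliary Estimates

*Proof of Lemma 2.4.* The measure $d\Gamma_0=\delta(\Sigma)\delta(\Omega)\,dk_0\cdots dk_3$ is finite on $K^4$, by (2.4). The function $WT$ can be approximated in $L^1(\Gamma_0)$ by finite sums of products of continuous functions of one variable. Since the three sequences are bounded, it suffices to pass to the limit in
$$I=\int_{K^4}\prod_{i=0}^3g^i(k_i)\,d\Gamma_0,$$
where three of the real functions $g^i$ converge weakly-$*$ and the fourth is fixed. Put
$$U^i(x,s)=\int_Ke^{\mathrm i(x\cdot k+s\omega(k))}g^i(k)\,dk .$$
The Hessian of $\omega$ has eigenvalues $-\frac14|k|^{-3/2}$ and $\frac12|k|^{-3/2}$, so the graph of $\omega$ has nonzero Gaussian curvature. The Stein–Tomas theorem [18, Chapter IX] therefore gives
$$\|U^i\|_{L^4(\mathbb R^3)}\le C_K\|g^i\|_{L^2}.$$

The product $U^0U^1$ is the Fourier transform of the image of $g^0(k_0)g^1(k_1)\,dk_0dk_1$ under the map $(k_0+k_1,\omega_0+\omega_1)$. The same holds for $U^2U^3$. The integral $I$ is the $L^2$ inner product of the densities of these two images. By Plancherel's theorem,
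$$I=(2\pi)^{-3}\int_{\mathbb R^3}U^0U^1\,\overline{U^2U^3}\,dx\,ds .$$
The three varying factors converge pointwise. Their product is bounded in $L^{4/3}$, so it converges weakly in that space. The fourth factor is fixed in $L^4$, and the lemma follows. ∎

*Proof of Lemma 2.5.* We first show that there is $c_*>0$ with the following property. If $r\le c_*|x|$ and $|B(x,r)\setminus S|\le c_*r^2$, then
$$\iiint T\,\delta(\Sigma)\delta(\Omega)\,\mathbf 1_S(k_1)\mathbf 1_S(k_2)\mathbf 1_S(k_3)\,dk_1dk_2dk_3>0\quad\text{for every }k_0\in B(x,r). \tag{A.1}$$

By rotation and scaling, take $x=e_1$. Write
$$k_0=e_1+ry,\qquad k_2=k_0+rp,\qquad k_3=k_0+rq,\qquad k_1=k_0+r(p+q).$$
As $r\to0$, the function $r^{-2}\Omega$ converges in $C^1_{\rm loc}$ to $p\cdot\mathsf Hq$, where $\mathsf H=\mathrm{diag}(-\frac14,\frac12)$. By Proposition 2.1, $T$ converges locally uniformly to a positive constant.

For each $y$ in the closed unit disc, we can choose independent vectors $p,q$ with $p\cdot\mathsf Hq=0$ such that $y+p$, $y+q$ and $y+p+q$ lie in the open disc. This is clear when $|y|<1$. When $|y|=1$, take an $\mathsf H$-orthogonal basis with neither vector perpendicular to $y$. Choose the signs so that $p\cdot y<0$ and $q\cdot y<0$, and scale both vectors down.

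At such a point, the derivatives of $p\cdot\mathsf Hq$ along the fibers of the three maps $(p,q)\mapsto p,\ q,\ p+q$ are $\mathsf Hp$, $\mathsf Hq$ and $\mathsf H(q-p)$. None of them vanishes. Restrict the measure $\delta(r^{-2}\Omega)\,dp\,dq$ to a small neighborhood of this point. For small $r$, it has mass at least $c$, and its images under the three maps have densities at most $C$. These bounds persist for nearby $y$, so by compactness they are uniform over the closed disc. The part of this measure on which some $k_i$, $i=1,2,3$, lies outside $S$ has mass at most $3Cc_*$. For small $c_*$ this is less than $c$, which proves (A.1).

Now suppose that the lemma fails for $S$. Then the integral in (A.1) vanishes for almost every $k_0\notin S$. Every ball that satisfies the hypotheses of (A.1) is therefore contained in $S$, up to a null set.

A small ball about a density point $x\ne0$ of $S$ is such a ball. Join $x$ to any $x'\neq0$ by a path that avoids the origin. Move a ball of fixed small radius $r$ along this path, in steps of length at most $c_*r/4$. By induction, each of these balls is contained in $S$ up to a null set. Hence the complement of $S$ is null, a contradiction. ∎
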